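# The eigencurve at irregular weight one points: an unconditional structure theorem and the Darmon–Lauder–Rotger conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be any prime and $g$ any weight one newform that is irregular at $p$. We prove that the completed local ring of the eigencurve at $g$ is cut out of a four-variable Galois deformation ring by the $2\times2$ minors of an explicit $2\times4$ matrix. We deduce the Darmon–Lauder–Rotger conjecture and compute the $q$-expansions of the corresponding non-classical generalized eigenforms. Earlier results required complex multiplication or the non-vanishing of $p$-adic regulators. We assume neither.

## 1. Introduction

Fix a prime $p$ and embeddings of $\bar{\mathbb Q}$ in $\mathbb C$ and $\bar{\mathbb Q}_p$. Normalize $\log_p p=0$. Let $g$ be a cuspidal newform of weight one, level $N$ prime to $p$ and character $\chi$, whose Hecke polynomial at $p$ has a double root $\alpha$. Put
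$$f=g(q)-\alpha g(q^p)=\sum a_nq^n.$$
We work over a finite extension $E$ of $\mathbb Q_p$, enlarged whenever convenient. The Artin representation $\rho$ of $g$ acts on $V=E^2$ by matrices with algebraic entries. It is unramified at $p$, and $\rho(\mathrm{Fr}_p)=\alpha$. We say that $g$ has RM (resp. CM) if $\rho$ is induced from a real (resp. imaginary) quadratic field, and that $g$ is exotic otherwise.

Let $(\mathcal T,\mathfrak m)$ be the completed local ring of the eigencurve at $f$. Let $S^\dagger[[f]]$ be the generalized eigenspace of $f$ in the overconvergent forms of weight one, tame level $N$ and character $\chi$. Let $S^\dagger[\mathfrak m^2]$ be the part killed by $\mathfrak m^2$. It is the direct sum of the classical plane $\langle g(q),g(q^p)\rangle$ and the space $S^\dagger[\mathfrak m^2]_0$ of forms whose first and $p$-th coefficients vanish.

### Previous results

* Darmon, Lauder and Rotger conjectured that $S^\dagger[\mathfrak m^2]_0\cong H^1(\mathbb Q,\mathrm{ad}^0\rho)$, so that $\dim S^\dagger[\mathfrak m^2]=4$ ([DLR, Conj. 4.1]; see [BD2, §2.5]). Assuming this, they described the $q$-expansions.
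* For CM forms, Betina and Dimitrov [BD1] described $\mathcal T$, identified it with the nilreduction of a deformation ring, and proved the conjecture. H. Lee had treated forms with both RM and CM.
* For CM forms, [BD2, Theorems A and B] give the $q$-expansions and the ordinary lines, assuming $\mathscr L_-(\varphi)\mathscr L_-(\bar\varphi)(\mathscr L_-(\varphi)+\mathscr L_-(\bar\varphi))\ne0$.
* For RM and exotic forms, the best result I know is that of Betina, Maksoud and Pozzi [BMP]. Under two non-vanishing hypotheses they show that $\mathrm{Spec}\,\mathcal T$ consists of four transversal branches étale over weight space. They deduce the conjecture and a multiplicity two theorem. Their hypotheses follow from open conjectures: four exponentials in the RM case, and weak $p$-adic Schanuel in the exotic case.

### New results

Normalize the Artin map to send uniformizers to arithmetic Frobenius elements. Choose $\sigma,\phi\in G_{\mathbb Q_p}$ corresponding to $1+2p$ and $p$. Let $\rho_R:G_{\mathbb Q,Np}\to \mathrm{GL}_2(R)$ be the universal deformation of $\rho$ to complete local $E$-algebras, with no local condition. Put $S=R[[u]]$ and $U=\alpha(1+u)$. Let $I\subset S$ be generated by the $2\times2$ minors of
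$$\Phi=\big(\ \rho_R(\sigma)-1\ \big|\ \rho_R(\phi)-U\ \big)\in M_{2\times4}(S).$$

**Theorem 1.** *The ring $S$ is a power series ring in four variables, and $U\mapsto U_p$ induces an isomorphism $S/I\cong\mathcal T$. In particular, $\mathcal T$ has embedding dimension $4$ and Cohen–Macaulay type $3$, and is never Gorenstein.*

Let $W=\mathrm{ad}^0\rho$, with the pairing $\langle a,b\rangle=\mathrm{tr}(ab)$. Let $H$ be the field cut out by $W$ and $G=\mathrm{Gal}(H/\mathbb Q)$. The prime $p$ splits completely in $H$. Let $\mathfrak p$ be the prime above it given by our embedding. For each prime $\lambda$ of $H$ choose $\pi_\lambda\in H^\times\otimes\mathbb Q$ with divisor $\lambda$. Define
$$\mathrm{Log}(x)=\sum_{\gamma\in G}\log_p(\gamma^{-1}x)\,\gamma\in\mathrm{End}(W),\qquad M=-\mathrm{Log}(\pi_{\mathfrak p}).$$
Since $\rho$ is odd and irreducible, Dirichlet's unit theorem shows that $\mathrm{Hom}_G(W_{\bar{\mathbb Q}},\bar{\mathbb Q}\otimes\mathcal O_H^\times)$ is a line. Choose a generator $\kappa_0$ and define $L\in W$ by $\langle L,a\rangle=\log_p\kappa_0(a)$.

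For $\ell\neq p$ fix a decomposition group at $\ell$. It determines a prime $\lambda$ of $H$, of residue degree $d_\ell$. Let $\Theta_\ell\in\mathrm{End}(V)$ be $\rho(\mathrm{Fr}_\ell)$ composed with the projector onto the inertia invariants.

**Theorem 2.** *The Darmon–Lauder–Rotger conjecture holds for every $g$ and $p$ as above. There is an isomorphism $a\mapsto f_a=\sum a_n^\dagger q^n$ from the plane $L^\perp\subset W$ onto $S^\dagger[\mathfrak m^2]_0$, where $a_1^\dagger=a_p^\dagger=0$ and*
$$a_\ell^\dagger=-\frac1{d_\ell}\,\mathrm{tr}\big(\Theta_\ell\cdot\mathrm{Log}(\pi_\lambda)(a)\big)\qquad\text{for every prime }\ell\ne p.$$
*With $\chi$ viewed modulo $Np$, the other coefficients are given by*
$$a^\dagger_{mn}=a_ma_n^\dagger+a_na_m^\dagger\quad\text{if }(m,n)=1,\qquad a^\dagger_{\ell^{r+1}}=a_\ell a^\dagger_{\ell^r}+a_\ell^\dagger a_{\ell^r}-\chi(\ell)a^\dagger_{\ell^{r-1}}.$$

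In the CM case this gives the $q$-expansions of [BD2, Theorem A], up to scaling, with no hypothesis on $\mathscr L$-invariants (Corollary 9).

Let $M^*$ be the adjoint of $M$. For $w=(x,y)\in V$ put
$$n_w=\begin{pmatrix}-xy&x^2\\-y^2&xy\end{pmatrix},\qquad C(w)=(M^*n_w)\,w\in V,\qquad F(w)=\det\big(Lw,\,C(w)\big).$$
Thus $F$ is a binary quartic form.

**Theorem 3.**

1. *$S^\dagger[[f]]=S^\dagger[\mathfrak m^2]$ if and only if $\langle n,Mn\rangle\ne0$ for every nonzero nilpotent $n\in L^\perp$. This always holds if $g$ has RM.*
2. *$F\neq0$, and its zeros in $\mathbb P(V)$ are exactly the reductions of the ordinary lines of the branches of the eigencurve through $f$.*
3. *$\mathcal T\cong E[[X_1,\dots,X_4]]/(X_iX_j)_{i\ne j}$ if and only if $F$ has four distinct zeros.*

I do not prove that the condition in (1) always holds for CM or exotic forms, or that the zeros of $F$ are always distinct. Theorems 1 and 2 hold whether or not these statements do.

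**Sources of ideas.** The invariants $L$ and $M$, and the use of residual ordinary lines, come from [BMP]. The shape of the formula in Theorem 2 is that of [DLR]. Adjoining a Frobenius eigenvalue and exploiting the non-semisimplicity of $U_p$ are ideas from the mod $p$ theory [Sn, CG, Wie]. The new ingredients are an unconditional non-vanishing theorem for $F$ in the exotic case (§4) and the study of the ring obtained by adjoining to $\mathcal T$ the slope of the ordinary line (§5).

## 2. Results used

Let $\Lambda=E[[X]]$ be the completed local ring of weight space. It is the universal deformation ring of $\det\rho$, and we take $X=\det\rho_R(\sigma)-1$. We use the following standard facts ([BD2, §§1.5, 1.6, 2.5], [BeD, §§5–7], [Wil]).

**(H1)** $\mathcal T$ is reduced and finite free over $\Lambda$. It is generated over $\Lambda$ by $U_p$ and the $T_\ell$ with $\ell\nmid Np$. It is also the completed localization at $f$ of Hida's full cuspidal ordinary Hecke algebra, so it contains every $T_n$, where $T_\ell=U_\ell$ for $\ell\mid Np$. The map $\mu\mapsto\sum\mu(T_n)q^n$ is a Hecke-equivariant isomorphism
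$$\mathrm{Hom}_E(\mathcal T/X\mathcal T,E)\cong S^\dagger[[f]].$$

**(H2)** There is a deformation $\rho_{\mathcal T}$ of $\rho$ to $\mathcal T$ whose determinant gives the $\Lambda$-algebra structure. For $\ell\ne p$, inertia at $\ell$ has finite image, and $T_\ell$ is the trace of $\mathrm{Fr}_\ell$ on its invariants. Over each field factor of $\mathcal K=\mathcal T[1/X]$ there is a $G_{\mathbb Q_p}$-stable line, the *ordinary line*, whose quotient is unramified with Frobenius acting by $U_p$.

We also use three general theorems. Let $\mathbb L$ be the $\bar{\mathbb Q}$-span of the $p$-adic logarithms of algebraic numbers. "Independent" will mean linearly independent over $\bar{\mathbb Q}$.

**Baker–Brumer** (see [Ma, §2.1]). The kernel of $\log_p$ on $\bar{\mathbb Q}\otimes H^\times$ is spanned by $p$. So $\log_p$ is injective on the sum of the nontrivial $G$-isotypic components. In particular $L\ne0$.

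**Roy** ([Ro, Cor. 1]; see [Ma, §2.2]). A $d\times l$ matrix over $\mathbb L$ has rank at least $d\vartheta/(1+\vartheta)$. Here $\vartheta$ is the least ratio $l'/d'$, with $d'>0$, such that invertible row and column operations over $\bar{\mathbb Q}$ bring the matrix to the form $\left(\begin{smallmatrix}A'&0\\ *&A''\end{smallmatrix}\right)$ with $A'$ of size $d'\times l'$.

**Wiles–Lenstra** [DRS, Criterion I]. Let $\mathcal O$ be a complete discrete valuation ring. Let $\mathcal A\to\mathcal B\to\mathcal O$ be surjections of complete Noetherian local $\mathcal O$-algebras, with $\mathcal B$ finite free over $\mathcal O$. Let $\wp=\ker(\mathcal A\to\mathcal O)$, and let $\eta$ be the image in $\mathcal O$ of the annihilator of $\ker(\mathcal B\to\mathcal O)$. If $\wp/\wp^2$ and $\mathcal O/\eta$ have the same finite length, then $\mathcal A\to\mathcal B$ is an isomorphism.

We need the following known consequence of Roy's theorem.

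**Lemma 4.** *If $v\in\bar{\mathbb Q}_p^d$ has independent coordinates, then at most $d(d-1)$ independent vectors of $\mathbb L^d$ are orthogonal to $v$.*

*Proof.* We use induction, the cases $d\le1$ being clear. Suppose there are $l=d(d-1)+1$ such vectors, and take them as the columns of a matrix. Its rank is at most $d-1$, so $\vartheta\le d-1$. Thus there is a block form with $l'\le(d-1)d'$. The block $A''$ has more than $(d-d')(d-1)$ independent columns in $\mathbb L^{d-d'}$. They are orthogonal to a vector with independent coordinates, contradicting the induction hypothesis. ∎

## 3. First-order deformations

For $x\in H^\times\otimes\mathbb Q$ and $b\in W_{\bar{\mathbb Q}}$, define a $G$-equivariant map $W_{\bar{\mathbb Q}}\to\bar{\mathbb Q}\otimes H^\times$ by
$$\kappa_{x,b}(a)=\sum_{\gamma\in G}\langle\gamma a,b\rangle\otimes\gamma^{-1}x.$$
Then $\log_p\kappa_{x,b}(a)=\langle\mathrm{Log}(x)a,b\rangle$. In particular, $\kappa_b:=\kappa_{\pi_{\mathfrak p},b}$ satisfies
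$$\log_p\kappa_b(a)=-\langle Ma,b\rangle,\qquad \mathrm{ord}_{\mathfrak p}\kappa_b(a)=\langle a,b\rangle.\tag{1}$$
Put $\nu=\log_p(1+2p)$. Since $G_H\supset G_{\mathbb Q_p}$ acts trivially on $W$, a cohomology class has well-defined values on $G_H$.

**Lemma 5.** *There is an isomorphism $a\mapsto c_a$ from $L^\perp$ onto $H^1(G_{\mathbb Q,Np},W)=H^1(\mathbb Q,W)$ such that*
$$c_a(\sigma)=\nu a,\qquad c_a(\phi)=Ma,\qquad c_a(\mathrm{Fr}_\lambda)=-\mathrm{Log}(\pi_\lambda)a\quad(\lambda\nmid p).$$

*Proof.* Both cohomology groups equal the group of continuous $G$-equivariant homomorphisms $G_H\to W$. Such homomorphisms are unramified outside $p$. By class field theory they correspond to the equivariant homomorphisms $(\mathcal O_H\otimes\mathbb Z_p)^\times\to W$ that kill $\mathcal O_H^\times$.

As $p$ splits completely, an equivariant homomorphism on $(\mathcal O_H\otimes\mathbb Z_p)^\times$ is $x\mapsto\mathrm{Log}(x)a$ for a unique $a\in W$. The maps $\kappa_{x,b}$ with $x$ a unit span $\bar{\mathbb Q}\kappa_0$, by averaging over $G$. So the homomorphism kills the units exactly when $\langle L,a\rangle=0$.

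The component of $c_a$ on $H_{\mathfrak p}^\times=\mathbb Q_p^\times$ is $x\mapsto\log_p(x)a+\mathrm{ord}(x)c_a(\phi)$. Global reciprocity for $\pi_{\mathfrak p}$ and $\pi_\lambda$ now gives the formulas. ∎

The space $H^1(G_{\mathbb Q,Np},E)$ is spanned by a class with values $\nu$ at $\sigma$ and $0$ at $\phi$. Hence $h^1(\mathrm{ad}\,\rho)=3$. The Euler characteristic formula $h^0-h^1+h^2=-2$ gives $h^2=0$. So $R$ and $S$ are power series rings in three and four variables.

Divide the two blocks of $\Phi$ by $\nu$ and $\alpha$; this does not change $I$. The tangent space of $S$ is $\mathfrak t=E\oplus L^\perp\oplus E$, with coordinates $(t,a,u)$. The entries of $\Phi$ lie in the maximal ideal $\mathfrak m_S$, and
$$d\Phi(t,a,u)=(\,t+a\mid Ma-u\,),\qquad dX=2\nu t.\tag{2}$$
For $0\ne w\in V$, let $\mathfrak t_w\subset\mathfrak t$ be the subspace on which $d\Phi$ has image in the line $Ew$.

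**Lemma 6.** *Projection to $a$ identifies $\mathfrak t_w$ with $\{L,n_w,M^*n_w\}^\perp$. Hence $\mathfrak t_w\ne0$ if and only if $F(w)=0$. Also $\dim\mathfrak t_w\le1$ unless $L\in En_w$.*

*Proof.* An element of $W$ preserves $Ew$ exactly when it is orthogonal to $n_w$. By (2), $(t,a,u)\in\mathfrak t_w$ means that $a$ and $Ma$ preserve $Ew$ and act on $V/Ew$ by $-t$ and $u$. This proves the first and last claims.

The map $W\to V$, $b\mapsto bw$, is onto with kernel $En_w$. So $L,n_w,M^*n_w$ are linearly dependent over $E$ exactly when $Lw$ and $C(w)$ are. ∎

In particular, the zero set of $F$ in $\mathbb P(V)$ does not depend on the basis of $V$.

## 4. Non-vanishing of the quartic

**Proposition 7.**

1. *$F$ is not identically zero.*
2. *If $L$ is nilpotent, then $g$ is exotic and $F$ has a zero $w\neq0$ with $L\notin En_w$.*

*Proof.* Write $L=\left(\begin{smallmatrix}l_1&l_2\\ l_3&-l_1\end{smallmatrix}\right)$ and $C=(C_1,C_2)$. Then
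$$F=l_1(xC_2+yC_1)+l_2\,yC_2-l_3\,xC_1.\tag{3}$$

**Dihedral forms.** Let $\rho$ be induced from a quadratic field $K$, taken real if possible. Choose an algebraic basis diagonalizing $\rho|_{G_K}$. Then $W=E\delta\oplus W'$, where $\delta=\mathrm{diag}(1,-1)$ and $W'=\langle E_{12},E_{21}\rangle$. This decomposition is orthogonal and $G$-stable, so we can write
$$M^*\delta=m_0\delta,\quad M^*E_{12}=m_{11}E_{12}+m_{21}E_{21},\quad M^*E_{21}=m_{12}E_{12}+m_{22}E_{21}.$$
This gives
$$C_1=(m_{11}-m_0)x^2y-m_{12}y^3,\qquad C_2=m_{21}x^3+(m_0-m_{22})xy^2.$$

Suppose $K$ is real. Then $\kappa_0$ comes from the fundamental unit of $K$, so $L=l_1\delta$ is invertible and
$$F=l_1\big(m_{21}x^4+(m_{11}-m_{22})x^2y^2-m_{12}y^4\big).$$
By (1), $\kappa_{E_{12}}$ is nonzero on $W'$. Since $E_{12}$ generates the $G$-module $W'$, we have $\kappa_{E_{12}}(E_{12})\ne0$. The same holds for $E_{21}$. By Baker–Brumer,
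$$m_{21}=\langle ME_{12},E_{12}\rangle\ne0,\qquad m_{12}=\langle ME_{21},E_{21}\rangle\ne0.\tag{4}$$
So $F\ne0$.

Suppose $g$ has CM but not RM. Here the argument is that of [BD1, §1]. The module $W'$ is irreducible and $\kappa_0(\delta)=0$, so $l_1=0$. By (1), the restrictions of $\kappa_0,\kappa_{E_{12}},\kappa_{E_{21}}$ to $W'$ are independent, and $\kappa_\delta(\delta)\ne0$. By Schur's lemma and Baker–Brumer, the seven numbers $l_2,l_3,m_0,m_{ij}$ are independent. In particular $L$ is invertible. We have
$$F=xy\Big[\big(l_2m_{21}+l_3(m_0-m_{11})\big)x^2+\big(l_2(m_0-m_{22})+l_3m_{12}\big)y^2\Big].$$
If $F=0$, the three independent vectors
$$(m_{21},\,m_0-m_{11}),\qquad(m_0-m_{22},\,m_{12}),\qquad(l_3,\,-l_2)$$
are orthogonal to $(l_2,l_3)$. This contradicts Lemma 4.

**Exotic forms.** Now $W$ is irreducible. By (1), $\kappa_0$ and the three maps $\kappa_b$, for $b$ in a basis of $W_{\bar{\mathbb Q}}$, are independent. By Schur's lemma and Baker–Brumer, the three $l_i$ and the nine entries of $M^*$ are independent.

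The linear map $M^*\mapsto C$ is defined over $\mathbb Q$. Its kernel consists of the endomorphisms of $W$ having every $n_w$ as an eigenvector, that is, of the scalars. So it maps onto the eight-dimensional space of pairs of binary cubics. Therefore *the three $l_i$ and the eight coefficients of $C_1,C_2$ are independent elements of $\mathbb L$.*

Suppose $F=0$. By (3), the five coefficient vectors of the triple of quartics $(xC_2+yC_1,\ yC_2,\ -xC_1)$ are orthogonal to $(l_1,l_2,l_3)$. Their last two coordinates show that they are independent. The vectors
$$(l_2,-l_1,0),\qquad(l_3,0,-l_1),\qquad(0,l_3,-l_2)$$
are also independent and orthogonal to $(l_1,l_2,l_3)$. The first family involves only coefficients of $C$, and the second only the $l_i$. We thus have eight independent vectors, while Lemma 4 allows six. This proves (1).

Suppose $L$ is nilpotent. As $l_2\ne0$, we can write $L=l_2n_{(1,z)}$. The numbers $k_i=l_2z^i$ for $i=0,1,2$ are $l_2,-l_1,-l_3$. So they are independent elements of $\mathbb L$, and $1,z,z^2$ are independent. Moreover
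$$F=l_2\,(y-zx)(C_2-zC_1).$$
If $(1:z)$ is the only zero of $F$, then $C_2-zC_1$ is a multiple of $(y-zx)^3$. Applying $\partial_x+z\partial_y$ gives
$$\partial_xC_2+z(\partial_yC_2-\partial_xC_1)-z^2\partial_yC_1=0.$$
The three coefficients of this identity give three vectors orthogonal to $(1,z,z^2)$. Their first coordinates show that they are independent. The four independent vectors
$$(k_1,-k_0,0),\quad(k_2,-k_1,0),\quad(0,k_1,-k_0),\quad(0,k_2,-k_1)$$
are also orthogonal to $(1,z,z^2)$. As before, the two families together are independent. These seven vectors contradict Lemma 4. ∎

## 5. Proof of Theorem 1

When $L$ is nilpotent we need one more input. For $p\ge5$ it is due to Mazur–Wiles and Ohta [MW, Oh]. We prove it for every $p$ in §7.

**Proposition 8.** *There is an exact sequence of $\mathcal T$-modules*
$$0\to\mathcal H^+\to\mathcal H\to\mathrm{Hom}_\Lambda(\mathcal T,\Lambda)\to0$$
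*with $\mathcal H^+\cong\mathcal T$. The module $\mathcal H$ has a $\mathcal T$-linear action of $G_{\mathbb Q}$ such that $\mathcal H\otimes\mathcal K\cong\rho_{\mathcal T}\otimes\mathcal K$ and inertia at $p$ acts on $\mathcal H^+$ by $\det\rho_{\mathcal T}$.*

By (H1) and (H2), $\rho_{\mathcal T}$ and $U\mapsto U_p$ define a surjection $S\to\mathcal T$. Over each factor of $\mathcal K$, the columns of $\Phi$ lie in the ordinary line. So the surjection factors through $S/I$. Let $\mathfrak n$ be the maximal ideal of $S/I$. Since $I\subset\mathfrak m_S^2$, we have $\mathfrak n/\mathfrak n^2=\mathfrak t^*$. We must show that $\mathfrak n\to\mathfrak m$ is injective.

### Step 1. The slope of the ordinary line

By Proposition 7 we may choose the basis of $V$ so that $F(0,1)\ne0$. Let $(x_1,\dots,x_4)$ and $(y_1,\dots,y_4)$ be the rows of $\Phi$. By Lemma 6, $\mathfrak t_{(0,1)}=0$, so the $x_j$ form a regular system of parameters of $S$. Write $y_j=\sum_k A_{jk}x_k$ with $A\in M_4(S)$. Put $\tilde Q(Y)=\det(Y-A)$, and let $Q\in E[Y]$ be its reduction modulo $\mathfrak m_S$.

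There is an $S$-linear endomorphism $\theta$ of $\mathfrak n$ with $\theta(x_j)=y_j$. Indeed, the relations among the $x_j$ in $\mathfrak m_S$ are generated by the Koszul relations, and $x_j\mapsto y_j$ sends these to the minors $x_iy_j-x_jy_i$. So we get a map $\mathfrak m_S\to\mathfrak n$. It sends $y_jx_i-y_ix_j$ to $y_jy_i-y_iy_j=0$, so it kills $I$.

The determinant trick gives $\tilde Q(\theta)=0$. On $\mathfrak t^*$ the characteristic polynomial of $\theta$ is $Q$, and the $\beta$-eigenspace of its transpose is $\mathfrak t_{(1,\beta)}$. So the roots of $Q$ are the $\beta$ with $F(1,\beta)=0$.

The $x_j$ generate $\mathfrak m$, so they do not all vanish in any factor of $\mathcal K$. Hence there is a unique $s\in\mathcal K$ with $y_j=sx_j$ for all $j$. The ordinary line is spanned by $(1,s)$. The map $\mathfrak n\to\mathfrak m$ carries $\theta$ to multiplication by $s$. Thus
$$s\,\mathfrak m\subset\mathfrak m,\qquad \tilde Q(s)=0.$$
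Put $B=\mathcal T[s]$. Then $\mathfrak m$ is an ideal of $B$, and $B/\mathfrak m=E[Y]/(P)$ for a monic divisor $P$ of $Q$.

By Hensel's lemma, $S[Y]/(\tilde Q)$ is a product of complete local rings indexed by the roots $\beta$ of $Q$. Let $e_\beta$ be the idempotents, and write $\mathfrak n_\beta,\mathfrak m_\beta,B_\beta$ for the corresponding summands of $\mathfrak n,\mathfrak m,B$. Then $B_\beta\ne0$ exactly when $P(\beta)=0$.

### Step 2. $P=Q$ when $L$ is not nilpotent

On the plane $\langle g(q),g(q^p)\rangle$, the $T_\ell$ with $\ell\neq p$ act by scalars, while $U_p-\alpha$ is nonzero and nilpotent. This gives a surjection $\mathcal T\to E[\epsilon]$, where $\epsilon^2=0$. The resulting deformation of $\rho$ has constant traces, so it is trivial. Hence $\partial_u=(0,0,1)\in\mathfrak t$ is tangent to $\mathrm{Spec}\,\mathcal T$.

Let $D\subset\mathfrak t^*$ be the largest $\theta$-stable subspace that vanishes on $\partial_u$. The kernel of $\mathfrak t^*\to\mathfrak m/\mathfrak m^2$ is $\theta$-stable and vanishes on $\partial_u$, so it lies in $D$. Since $P(s)\mathfrak m\subset\mathfrak m^2$, the operator $P(\theta)$ kills $\mathfrak t^*/D$. The dual of $\mathfrak t^*/D$ has $\partial_u$ as a cyclic vector. Therefore
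$$\text{the characteristic polynomial of }\theta\text{ on }\mathfrak t^*/D\text{ divides }P.\tag{5}$$

Every element of $\mathfrak t^*$ is the first coordinate of
$$(t+a)v+(Ma-u)v'$$
for a unique pair $(v,v')\in V^2$, and $\theta$ sends it to the second coordinate. For an element of $D$ both coordinates vanish on $\partial_u$, so $v'=0$. Thus $\dim D\le2$. If $\dim D=2$, then $D$ contains all four entries of $t+a$. This is impossible, because they span a space of dimension three.

Suppose $\dim D=1$. Let $(v,0)$ correspond to a generator, with eigenvalue $\beta_0$. Then $(t+a)v\in E\cdot(1,\beta_0)$ for all $t\in E$ and $a\in L^\perp$. Taking $a=0$ shows that $v$ spans this line. So $L^\perp$ preserves the line, which means $L\in En_{(1,\beta_0)}$.

Consequently, if $L$ is not nilpotent, then $D=0$ and (5) gives $P=Q$.

### Step 3. $P=Q$ in all cases

Suppose $P\ne Q$. By Step 2, $L\in En_{(1,\beta_0)}$ and $P=Q/(Y-\beta_0)$ has degree three. So
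$$B=\mathcal T+\mathcal Ts+\mathcal Ts^2,\qquad B\ne\mathcal T.$$
By Proposition 7(2), $Q$ has a root $\beta\ne\beta_0$. It is a root of $P$, so $B_\beta\ne0$. By Lemma 6, $\theta-\beta$ has one-dimensional cokernel on $\mathfrak t^*$. By Nakayama's lemma, $\mathfrak m_\beta=zB_\beta$ for some $z\in\mathfrak m_\beta$. Since $e_\beta X\in\mathfrak m_\beta$, the element $z$ is a unit of $e_\beta\mathcal K$.

Embed the module $\mathcal H$ of Proposition 8 equivariantly in $\mathcal K^2$. As $\rho$ is absolutely irreducible, the image of $\rho_{\mathcal T}$ spans $M_2(\mathcal T)$. So $\mathcal H=\mathfrak a\oplus\mathfrak a$ for a fractional ideal $\mathfrak a$.

The operator $\sigma-1$ acts on $\mathcal H^+$ by $X$, and its image lies in $\mathcal K\cdot(1,s)$. Since $\mathcal H/\mathcal H^+$ is torsion-free, it follows that $\mathcal H^+=\mathcal H\cap\mathcal K\cdot(1,s)$. The quotient is the image of $(m,m')\mapsto m'-sm$. After scaling $\mathfrak a$ by a unit of $\mathcal K$, we obtain
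$$\{m\in\mathfrak a: sm\in\mathfrak a\}=\mathcal T,\qquad \omega:=\mathfrak a+s\mathfrak a\cong\mathrm{Hom}_\Lambda(\mathcal T,\Lambda).$$
This has three consequences.

* We have $1,s\in\mathfrak a$, so $1,s,s^2\in\omega$ and $B\subset\omega$.
* The module $\mathfrak m\omega=\mathfrak m\mathfrak a$ lies in $\mathfrak a$ and is stable under $s$. So it is an ideal of $\mathcal T$, and it is proper because $s\notin\mathcal T$. Thus $\mathfrak m\omega\subset\mathfrak m$.
* By $\Lambda$-duality $\mathrm{End}_{\mathcal T}(\omega)=\mathcal T$. So every element of $\mathcal K$ that preserves $\omega$ lies in $\mathcal T$.

The second point gives $z\omega\subset\mathfrak m_\beta=zB_\beta$, hence $e_\beta\omega\subset B_\beta$. By the first, $B_\beta\,\omega\subset B_\beta\subset\omega$. By the third, $B_\beta\subset\mathcal T$. Since $\mathcal T$ is local, the nonzero idempotent $e_\beta\in B$ is $1$. Then $B=\mathcal T$, a contradiction.

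### Step 4. The numerical criterion

Fix a root $\beta$ of $P=Q$, of multiplicity $k$. Put $Z=Y-\beta$ and $\mathcal O=E[[Z]]$. This ring acts on $\mathfrak n_\beta$ and $\mathfrak m_\beta$. Its action commutes with that of $S$, so multiplication on these ideals is $\mathcal O$-bilinear. We therefore have surjections of rings
$$\mathcal A=\mathcal O\oplus\mathfrak n_\beta\ \longrightarrow\ \mathcal B=\mathcal O\oplus\mathfrak m_\beta\ \longrightarrow\ \mathcal O.$$
The ring $\mathcal A$ is a quotient of $\mathcal O[[x_1,\dots,x_4]]$, through $x_j\mapsto e_\beta x_j$. So it is complete, local and Noetherian. The ring $\mathcal B$ embeds in $\mathcal O\times B_\beta$ by
$$(h,m)\mapsto(h,\ h(s-\beta)+m).$$

Choose $c\in E$ such that $s-\beta+cX$ is a unit of $\mathcal K$; this excludes only finitely many $c$. Give $\mathcal A$ and $\mathcal B$ the new $\mathcal O$-algebra structure $Z\mapsto Z+c\,e_\beta X$. The maps to $\mathcal O$ remain $\mathcal O$-algebra maps. Now $Z$ acts as a non-zero-divisor on the one-dimensional complete local ring $B_\beta$. So $B_\beta$, and hence $\mathcal B$, is finite free over $\mathcal O$.

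Distinct summands of $\mathfrak n$ have product zero, being ideals with zero intersection. So $\wp/\wp^2=\mathfrak n_\beta/\mathfrak n_\beta^2$ is the generalized $\beta$-eigenspace of $\mathfrak t^*$. It has length $k$.

The ideal $\mathfrak m_\beta$ contains a non-zero-divisor of $B_\beta$. So $(h,m)$ annihilates it exactly when $h(s-\beta)+m=0$. Thus $\mathcal O/\eta=B_\beta/\mathfrak m_\beta$. This has length $k$, because $P=Q$.

The Wiles–Lenstra criterion gives $\mathfrak n_\beta\cong\mathfrak m_\beta$. Summing over $\beta$ gives $S/I\cong\mathcal T$.

Since $I\subset\mathfrak m_S^2$, the embedding dimension is four. Since $I$ has height three, the Eagon–Northcott complex $0\to S^3\to S^8\to S^6\to S$ is a minimal free resolution of $\mathcal T$. So the type is three. ∎

## 6. Consequences

**Proof of Theorem 2.** By (H1), $S^\dagger[\mathfrak m^2]_0$ is the space of tangent vectors of $\mathcal T$ that kill $X$ and $U_p-\alpha$. By Theorem 1 and (2), these are all the vectors $(0,a,0)$ with $a\in L^\perp$. They correspond to the deformations $(1+\epsilon c_a)\rho$. By Lemma 5 this proves the conjecture.

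The coefficient $a_n^\dagger$ is the derivative of $T_n$ along $(0,a,0)$. The recursions follow by differentiating the Hecke relations in $\mathcal T/X\mathcal T$.

Let $\ell\ne p$. Inertia at $\ell$ has finite image in the deformation, so we may choose the cocycle $c_a$ to vanish on it. Then (H2) gives $a_\ell^\dagger=\mathrm{tr}(c_a(\mathrm{Fr}_\ell)\Theta_\ell)$. The matrix $\Theta_\ell$ commutes with the decomposition group. So $\gamma\mapsto\mathrm{tr}(c_a(\gamma)\Theta_\ell)$ is an unramified homomorphism on that group, and
$$d_\ell\,a_\ell^\dagger=\mathrm{tr}(c_a(\mathrm{Fr}_\lambda)\Theta_\ell).$$
Lemma 5 finishes the proof. ∎

**Proof of Theorem 3.** (1) By (H1), the equality holds exactly when $\mathfrak m^2\subset X\mathcal T$. By (2), a nonzero nilpotent $n\in L^\perp$ with $\langle n,Mn\rangle=0$ exists exactly when some $\mathfrak t_w$ contains a nonzero vector killed by $dX$.

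Suppose there is such a vector. The quadratic terms of all the minors vanish on it. So they do not span the quadratic forms on $\ker dX$. By Theorem 1, $\mathfrak m^2$ is nonzero in $\mathcal T/X\mathcal T$.

Suppose there is none. Then $dX$ kills no eigenvector of the transpose of $\theta$, so it is a cyclic vector for $\theta$ on $\mathfrak t^*$. By Nakayama's lemma $\mathfrak m=XB$, and so $\mathfrak m^2=X\mathfrak m$.

In the RM case, the nilpotent elements of $L^\perp=W'$ are the multiples of $E_{12}$ and $E_{21}$. The condition then holds by (4).

(2) We know that $F\neq0$. The ring $B$ lies between $\mathcal T$ and its normalization. So the residues of $s$ on the normalized branches are exactly the roots of $P$. Since $P=Q$, the claim follows from Step 1.

(3) Suppose $Q$ has four simple roots. Then each $B_\beta$ has maximal ideal $\mathfrak m_\beta$, and $\dim\mathfrak m_\beta/\mathfrak m_\beta^2=1$. So $B_\beta$ is a power series ring in one variable, and $\mathcal T=E\oplus\bigoplus\mathfrak m_\beta$ has the stated form. Conversely, if $\mathcal T$ has that form, its normalization modulo $\mathfrak m$ is $E^4$. The subring $B/\mathfrak m=E[Y]/(Q)$ is then reduced. ∎

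For the next statement we use the notation of [BD2, §§2.6, 3.1, 3.2]. Thus $\rho=\mathrm{Ind}_K^{\mathbb Q}\psi$ with $K$ imaginary, $\varphi=\psi/\bar\psi$, and complex conjugation $\tau$ swaps the two basis vectors. We write $\mathfrak l$ for the prime of $K$ below $\lambda$.

**Corollary 9.** *With no hypothesis on $\mathscr L_-(\varphi)$ or $\mathscr L_-(\bar\varphi)$, the space $S^\dagger[\mathfrak m^2]_0$ has a basis $f_\delta,f_{a'}$ with the following coefficients at primes $\ell\ne p$.*

| $\ell$ | $a_\ell(f_\delta)$ | $a_\ell(f_{a'})$ |
|---|---|---|
| split in $K$ | $(\mathscr L_{\mathfrak l}-\mathscr L_{\bar{\mathfrak l}})(\psi(\mathfrak l)-\psi(\bar{\mathfrak l}))$ | $0$ |
| inert, $\psi$ unramified at $\mathfrak l$ | $0$ | $\mathscr L_{\psi,\ell}$ |
| ramified, $\psi$ unramified at $\mathfrak l$ | $0$ | $\psi(\mathfrak l)\mathscr L_{\psi,\ell}$ |
| non-split, $\psi$ ramified at $\mathfrak l$ | $0$ | $0$ |

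*Proof.* Take $\delta=\mathrm{diag}(1,-1)$. Then
$$\mathrm{Log}(x)\delta=\big(\log_pN_{H/K}x-\log_p\tau N_{H/K}x\big)\,\delta.$$
So $\delta\in L^\perp$, and Theorem 2 gives the coefficients of $f_\delta$.

Take $a'=E_{12}+\mathscr S_\varphi E_{21}$. The matrix $\mathrm{Log}(x)a'$ is antidiagonal, with upper entry
$$\log_px_\varphi+\mathscr S_\varphi\log_p\tau x_\varphi,\qquad x_\varphi=\sum_{h\in\mathrm{Gal}(H/K)}\varphi^{-1}(h)\otimes hx.$$
This entry vanishes on units by the definition of $\mathscr S_\varphi$. Since $x_\varphi\neq0$ for some unit $x$, we get $a'\in L^\perp$.

In the first row of the table $\Theta_\ell$ is diagonal, and in the last it is zero. In the two middle rows, let $\gamma\notin G_K$ be the element of the decomposition group used in [BD2] to define $\mathscr L_{\psi,\ell}=\psi(\tau\gamma)\mathscr L_{\varphi,\lambda}$. The matrix $c_{a'}(\mathrm{Fr}_\lambda)$ has upper entry $\mathscr L_{\varphi,\lambda}$ and commutes with $\rho(\gamma)$. Hence
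$$\mathrm{tr}\big(\rho(\gamma)\,c_{a'}(\mathrm{Fr}_\lambda)\big)=2\mathscr L_{\psi,\ell}.$$
For inert $\ell$ we have $d_\ell=2$ and $\Theta_\ell=\rho(\gamma)$. For ramified $\ell$ we have $d_\ell=1$ and $\Theta_\ell=\psi(\mathfrak l)(1+\rho(\gamma))/2$. ∎

The multiplicity two theorem of [BMP, Theorem B] also becomes unconditional.

**Corollary 10.** *We have $\mathcal H/\mathfrak m\mathcal H\cong\rho\oplus\rho$. The module $\mathcal H$ is not free, and the sequence of Proposition 8 does not split over $\mathcal T$.*

*Proof.* As in Step 3, $\mathcal H=\rho_{\mathcal T}\otimes\mathfrak a$ for a fractional ideal $\mathfrak a$. So its minimal number of generators is even. By Proposition 8 and Theorem 1 this number is three or four, hence four. This gives the first two claims. A splitting would give a surjection $\mathfrak a\to\mathcal T$. That would be an isomorphism by rank, but $\mathfrak a$ needs two generators. ∎

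## 7. Proof of Proposition 8

The pairing in (c) is Ohta's [Oh]. For results related to (a), see [Ca].

For $r\ge2$, let $X_r/\mathbb Q$ be the modular curve of level $\Gamma_1(Np^r)$, in the model classifying embeddings of $\mu_{Np^r}$. The cusp $\infty$ is rational in this model. Note that $N\ge5$, since $g$ exists. For standard facts on $X_r$, see [DI, §§9–12].

Let $J_r$ be the Jacobian. Let Hecke operators act on it so as to induce the usual action on differentials. Let $e$ be the ordinary projector and $\mathfrak h_r$ the ordinary Hecke algebra over $\mathbb Z_p$. Let $\mathcal S_r$ be the module of weight two cusp forms with $q$-expansion in $\mathbb Z_p[[q]]$, viewed as differentials. Then $e\mathcal S_r=\mathrm{Hom}(\mathfrak h_r,\mathbb Z_p)$. Let $\Omega_r$ be the cotangent space of the Néron model of $J_r$ over $\mathbb Z_p$.

### (a) The equality $e\Omega_r=e\mathcal S_r$

The moduli problem gives a smooth, non-proper model of $X_r$ over $\mathbb Z_p$. Its special fibre is geometrically irreducible, and $q$ is a formal parameter along $\infty$. The Néron mapping property gives $\Omega_r\subset\mathcal S_r$.

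For the converse, expand $\xi\in e\mathcal S_r$ at a cusp $c$ as $\sum b_nt^n\,dt/t$, where $t$ is the standard local parameter. Put $\|\xi\|_c=\sup|b_n|$, which is finite. Define the depth of a cusp $a/b$, in lowest terms, as $\min(r,\mathrm{ord}_pb)$. Let $\beta_v$ be the supremum of $\|\xi\|_c$ over all $\xi\in e\mathcal S_r$ and all cusps of depth $v$. The cusps of depth $r$ lie on the smooth model, so $\beta_r\le1$ by the $q$-expansion principle.

We have $U_p=\pi_*\pi'^*$, where $\pi(z)=z$ and $\pi'(z)=z/p$ on the curve of level $\Gamma_1(Np^r)\cap\Gamma^0(p)$. Near a cusp each map has the form $t\mapsto\zeta t^k$, with $\zeta$ a root of unity. Pullback multiplies the norm by $|k|$, and trace does not increase it.

If $p\nmid a$, then $\pi'$ sends $a/b$ to $a/(pb)$, raising the depth by one unless it is already $r$. If $p\mid a$, then $a/b$ and its image $(a/p)/b$ both have depth zero and width $Np^r/\gcd(Np^r,b)$, and $\pi'$ has ramification index $p$ there. Since $U_p$ is bijective on $e\mathcal S_r$, we obtain
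$$\beta_v\le\beta_{v+1}\quad(1\le v<r),\qquad\beta_0\le\max(\beta_1,|p|\beta_0).$$
So every $\xi\in e\mathcal S_r$ has integral expansion at every cusp.

The Atkin–Lehner isomorphism identifies $X_r$ over $\mathbb Q$ with the curve classifying points of order $Np^r$. The latter has a regular proper model $\mathcal X$ over $\mathbb Z_p$, finite and flat over the $j$-line [KM, Ch. 5 and 10]. A function $h$ on its affine part is integral over $\mathbb Z_p[j]$, so it has integral expansions at all cusps. Hence $\mathrm{Tr}(h\xi)\in\mathbb Q_p[j]\,dj$ has integral $q$-expansion, and lies in $\mathbb Z_p[j]\,dj$.

By duality for finite maps, $\xi$ is a section of the dualizing sheaf $\omega_{\mathcal X}$ on the affine part. It is also one on the generic fibre, and hence everywhere, by normality.

Since $\mathcal X$ is regular and has a section, $\mathrm{Pic}^0_{\mathcal X}$ is the identity component of the Néron model [BLR, Thm. 9.5/4]. Its Lie algebra is $H^1(\mathcal X,\mathcal O)$, whose dual is $H^0(\mathcal X,\omega_{\mathcal X})$. Thus $\xi\in\Omega_r$.

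### (b) The submodule

Let $\mathcal G_r$ be the $e$-part of the formal group of the Néron model. By (a), its invariant differentials are $e\mathcal S_r$. So its Lie algebra is free of rank one over $\mathfrak h_r$, generated by the functional "first coefficient".

Modulo $p$, the Cartier operator acts on $q$-expansions as $U_p$, which is bijective. So $\mathcal G_r$ becomes a power of $\hat{\mathbb G}_m$ over the Witt vectors $\breve{\mathbb Z}_p$ of $\bar{\mathbb F}_p$. If $Y_r$ is its cocharacter module, then, functorially,
$$T_p\mathcal G_r=Y_r(1),\qquad Y_r\otimes\breve{\mathbb Z}_p=\mathrm{Lie}\,\mathcal G_r\otimes\breve{\mathbb Z}_p.$$
Put $\mathcal H_r=eT_pJ_r$ and $\mathcal H_r^+=T_p\mathcal G_r$. Then $\mathcal H_r^+$ is free of rank one over $\mathfrak h_r$, by faithfully flat descent. Inertia acts on it by the cyclotomic character. It is saturated in $\mathcal H_r$, because the torsion points of $\mathcal G_r$ inject into $J_r$.

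The projection $\pi_1:X_{r+1}\to X_r$ is surjective on these Lie algebras, so it maps $\mathcal H_{r+1}^+$ onto $\mathcal H_r^+$. Hence $\mathcal H_\infty^+=\varprojlim\mathcal H_r^+$ is free of rank one over $\mathfrak h=\varprojlim\mathfrak h_r$.

### (c) The quotient

Identify $T_pJ_r$ with $H_1(X_r(\mathbb C),\mathbb Z_p)$. Let $(x,y)_r=x\cdot w_ry$ be the intersection pairing twisted by the Atkin–Lehner involution. It is perfect and alternating, and the Hecke operators are self-adjoint. Every cyclic Hecke submodule is therefore isotropic. Since $\mathcal H_r^+$ is saturated and has half the rank of $\mathcal H_r$,
$$\mathcal H_r/\mathcal H_r^+\cong\mathrm{Hom}(\mathcal H_r^+,\mathbb Z_p).$$

Put $\Gamma=1+2p\mathbb Z_p$, $\Gamma_r=1+p^r\mathbb Z_p$, $\mathbf\Lambda_r=\mathbb Z_p[\Gamma/\Gamma_r]$ and $\mathbf\Lambda=\varprojlim\mathbf\Lambda_r$, acting by diamond operators. Let $\pi_2:X_{r+1}\to X_r$ be $z\mapsto pz$. Then $w_r\pi_1=\pi_2w_{r+1}$. On differentials one checks that $\pi_2^*\pi_{1*}=U_p\,\mathrm{Nm}$ as endomorphisms of $J_{r+1}$, where $\mathrm{Nm}$ is the sum of the diamond operators in $\Gamma_r/\Gamma_{r+1}$. So
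$$(\pi_{1*}x,\pi_{1*}y)_r=(x,U_p\,\mathrm{Nm}\,y)_{r+1}.$$
It follows that the $\mathbf\Lambda_r$-valued pairings
$$[x,y]_r=\sum_{\gamma\in\Gamma/\Gamma_r}\big(x,U_p^r\langle\gamma\rangle^{-1}y\big)_r\,[\gamma]$$
are compatible as $r$ varies. With $\mathcal H_\infty=\varprojlim\mathcal H_r$, we get
$$\mathcal H_\infty/\mathcal H_\infty^+\cong\varprojlim\mathrm{Hom}_{\mathbf\Lambda}(\mathfrak h_r,\mathbf\Lambda_r)=\mathrm{Hom}_{\mathbf\Lambda}(\mathfrak h,\mathbf\Lambda).$$
The last equality uses Hida's control theorem, in the weak form that $\mathfrak h\otimes_{\mathbf\Lambda}\mathbf\Lambda_r\to\mathfrak h_r$ is onto with finite kernel ([Hi, §3.2]; [GK] for $p=2$).

The ring $\mathcal T$ is a direct factor of $\mathfrak h\otimes_{\mathbf\Lambda}\Lambda$. Tensoring over $\mathfrak h$ with $\mathcal T$ gives the exact sequence of Proposition 8.

### (d) The Galois action

Define $\mathcal H$ as $(\mathcal H_\infty\otimes_{\mathfrak h}\mathcal T)(-1)$ twisted by $\det\rho_{\mathcal T}$. By (b), inertia acts on $\mathcal H^+$ by $\det\rho_{\mathcal T}$.

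In our model the Eichler–Shimura relation on $T_pJ_r$ reads
$$T_\ell=\langle\ell\rangle\mathrm{Fr}_\ell+\ell\,\mathrm{Fr}_\ell^{-1},$$
and $\det\rho_{\mathcal T}(\mathrm{Fr}_\ell)=\ell\langle\ell\rangle$. By Chebotarev's theorem, every $\gamma\in G_{\mathbb Q}$ acting on $\mathcal H$ is therefore killed by the characteristic polynomial of $\rho_{\mathcal T}(\gamma)$.

A module with this property for an absolutely irreducible two-dimensional representation over a field is a direct sum of copies of that representation [BoLR]. Since $\mathcal H\otimes\mathcal K$ is free of rank two, it is isomorphic to $\rho_{\mathcal T}\otimes\mathcal K$. ∎

## References

* [BD1] A. Betina, M. Dimitrov, *Geometry of the eigencurve at CM points and trivial zeros of Katz $p$-adic $L$-functions*, Adv. Math. 384 (2021).
* [BD2] A. Betina, M. Dimitrov, *A geometric view on Iwasawa theory*, arXiv:2011.06579.
* [BeD] J. Bellaïche, M. Dimitrov, *On the eigencurve at classical weight 1 points*, Duke Math. J. 165 (2016).
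* [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
* [BMP] A. Betina, A. Maksoud, A. Pozzi, *The eigencurve at crystalline points with scalar Frobenius and Gross–Stark regulators*, arXiv:2502.00876.
* [BoLR] N. Boston, H. Lenstra, K. Ribet, *Quotients of group rings arising from two-dimensional representations*, C. R. Acad. Sci. Paris 312 (1991).
* [Ca] B. Cais, *The geometry of Hida families I: $\Lambda$-adic de Rham cohomology*, arXiv:1407.5707.
* [CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).
* [DI] F. Diamond, J. Im, *Modular forms and modular curves*, in *Seminar on Fermat's Last Theorem*, AMS, 1995.
* [DLR] H. Darmon, A. Lauder, V. Rotger, *First order $p$-adic deformations of weight one newforms*, arXiv:1903.02818.
* [DRS] B. de Smit, K. Rubin, R. Schoof, *Criteria for complete intersections*, in *Modular Forms and Fermat's Last Theorem*, Springer, 1997.
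* [GK] E. Ghate, N. Kumar, *Control theorems for ordinary 2-adic families of modular forms*, in *Automorphic Representations and $L$-functions*, TIFR, 2013.
* [Hi] H. Hida, *Geometric Modular Forms and Elliptic Curves*, 2nd ed., World Scientific, 2012.
* [KM] N. Katz, B. Mazur, *Arithmetic Moduli of Elliptic Curves*, Princeton, 1985.
* [Ma] A. Maksoud, *On the rank of Leopoldt's and Gross's regulator maps*, arXiv:2201.08203.
* [MW] B. Mazur, A. Wiles, *On $p$-adic analytic families of Galois representations*, Compositio Math. 59 (1986).
* [Oh] M. Ohta, *On the $p$-adic Eichler–Shimura isomorphism for $\Lambda$-adic cusp forms*, J. reine angew. Math. 463 (1995).
* [Ro] D. Roy, *Matrices whose coefficients are linear forms in logarithms*, J. Number Theory 41 (1992).
* [Sn] A. Snowden, *Singularities of ordinary deformation rings*, Math. Z. 288 (2018).
* [Wie] G. Wiese, *Multiplicities of Galois representations of weight one*, Algebra Number Theory 1 (2007).
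* [Wil] A. Wiles, *On ordinary $\lambda$-adic representations associated to modular forms*, Invent. Math. 94 (1988).
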